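\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\N}{\mathbb N}
\newcommand{\FIN}{\mathrm{FIN}}
\newcommand{\FU}{\mathrm{FU}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}

\begin{document}
\title{Every union ultrafilter is stable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05D10, 03E05; Secondary 54D80}

\begin{abstract}
We prove in ZFC that every union ultrafilter is stable. This had been open since Blass introduced the two notions in 1987. It follows that an ultrafilter containing witnesses to Hindman's theorem also contains witnesses to the Milliken--Taylor theorem, to the block Ramsey theorem of Farmaki and Negrepontis for every countable ordinal, and to Milliken's theorem for analytic partitions. The proof encodes a countable sequence of finite-union sets in one explicit two-colouring, defined by counting Schreier-large sets of records. The same colouring gives stability for the analogous ultrafilters on $\FIN_k$ and on located variable words, for full filters on vector spaces, and for strongly summable ultrafilters on all abelian groups.
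\end{abstract}
\maketitle

\section{Introduction}

Let $\N=\{1,2,\dots\}$ and $\omega=\N\cup\{0\}$, and let $\FIN$ be the set of nonempty finite subsets of $\N$. Write $s<t$ if $\max s<\min t$. A \emph{block sequence} is a finite or infinite sequence $s_1<s_2<\cdots$ in $\FIN$. For a pairwise disjoint family $X\subseteq\FIN$, let $\FU(X)$ be the set of nonempty finite unions of members of $X$.

Hindman's theorem \cite{Hin} says that every finite colouring of $\FIN$ is constant on $\FU(X)$ for some infinite block sequence $X$. Milliken \cite{Mil} and Taylor \cite{Tay} extended it to colourings of block sequences of a fixed finite length. Farmaki and Negrepontis \cite{FN} continued this hierarchy through the countable ordinals. They defined families $\B^\xi$ of finite block sequences and proved the corresponding partition theorem for each $\xi<\omega_1$. For finite $k$, the family $\B^k$ consists of the block sequences of length $k$. So Hindman's theorem is the level $\xi=1$.

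The higher levels are derived from the first by infinitely many applications of Hindman's theorem and a diagonalization. It is a basic question whether the diagonalization is an additional ingredient. Ultrafilters make the question precise. For the classical Ramsey hierarchy it is additional: every nonprincipal ultrafilter on $\N$ witnesses the pigeonhole principle, but only the selective ones witness Ramsey's theorem for pairs. For blocks, Blass \cite{Bla} introduced the following notions.

\begin{defn}
An ultrafilter $\U$ on $\FIN$ is a \emph{union ultrafilter} if it has a base of sets $\FU(X)$ with $X$ infinite and pairwise disjoint. It is an \emph{ordered-union ultrafilter} if the families $X$ can be taken to be block sequences. A union ultrafilter is \emph{stable} if, whenever $\FU(X_n)\in\U$ for all $n\in\N$, there is $\FU(Y)\in\U$ such that $Y\setminus\FU(X_n)$ is finite for every $n$.
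\end{defn}

\subsection*{What was known}
The ordered-union ultrafilters are exactly those that contain a witness to every instance of Hindman's theorem. Blass \cite[Theorem 4.2]{Bla} proved that such an ultrafilter witnesses the Milliken--Taylor theorem if and only if it is stable. Krautzberger \cite{Kra} characterized stability for general union ultrafilters.

Stable ordered-union ultrafilters exist under CH \cite{Bla}, and even under $\operatorname{cov}(\mathcal M)=\mathfrak c$ \cite{Eis}. Blass and Hindman \cite{BH} showed that ZFC does not prove the existence of union ultrafilters, and that under CH some union ultrafilters are not ordered-union. Raghavan and Stepr\=ans \cite{RS} built a model with $2^{\aleph_0}$ pairwise non-isomorphic selective ultrafilters and no \emph{stable} ordered-union ultrafilter.

It remained unknown whether stability can fail. For union ultrafilters this is \cite[Question 4.17(3)]{Kra}; see also \cite[\S3]{FH}. For ordered-union ultrafilters, the survey of Kuzeljevic and Raghavan \cite{KR} calls it ``a long-standing basic open problem in this area''.

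\subsection*{Results}
We settle both forms of the problem.

\begin{thmA}
Every union ultrafilter is stable. In particular, every ordered-union ultrafilter is stable.
\end{thmA}

So, for ultrafilters, the whole block Ramsey hierarchy collapses to its first level.

\begin{thmB}
The following are equivalent for an ultrafilter $\U$ on $\FIN$, where $X$ ranges over infinite block sequences.
\begin{enumerate}
\item $\U$ is an ordered-union ultrafilter.
\item For some countable ordinal $\xi\ge1$, every $2$-colouring of $\B^\xi$ is constant on the members of $\B^\xi$ with terms in $\FU(X)$, for some $\FU(X)\in\U$.
\item The statement in \textup{(2)} holds for every countable ordinal $\xi\ge1$.
\item For every analytic set $\X\subseteq\FIN^{\N}$ there is $\FU(X)\in\U$ such that the infinite block sequences with terms in $\FU(X)$ lie all inside or all outside $\X$.
\end{enumerate}
The same equivalence holds with ``union'' in \textup{(1)} if $X$ ranges over infinite pairwise disjoint families.
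\end{thmB}

Here $\FIN$ is discrete and $\FIN^\N$ has the product topology.

Theorem A removes the stability hypothesis from every result on stable union ultrafilters. Here are two instances, obtained from \cite[Theorem 4.2]{Bla} and \cite{RS} respectively.

\begin{cor}
\textup{(i)} Let $\U$ be an ordered-union ultrafilter. Every function on $\FIN$ has, on some member of $\U$, the same fibres as one of the following five: a constant, $\min$, $\max$, $(\min,\max)$, the identity.

\textup{(ii)} It is relatively consistent with ZFC that there are $2^{\aleph_0}$ pairwise non-isomorphic selective ultrafilters and no ordered-union ultrafilter at all.
\end{cor}

An ultrafilter on an abelian group is \emph{strongly summable} if it has a base of sets $\FS(x_i:i\in\N)=\{\sum_{i\in s}x_i:s\in\FIN\}$. Such an ultrafilter need not be additively isomorphic to a union ultrafilter \cite{FB}. Nevertheless we have the following.

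\begin{thmC}
Let $p$ be a nonprincipal strongly summable ultrafilter on an abelian group, and let $F_1,F_2,\ldots\in p$. Then there is a sequence $(x_i)$ with $\FS(x_i:i\in\N)\in p$ such that each $F_n$ contains $\FS(x_i:i\ge m)$ for some $m$.
\end{thmC}

All these results come from Theorem \ref{thm:colouring}, a colouring theorem that does not mention ultrafilters. We prove it for located words, at no extra cost. It therefore also applies to Gowers' space $\FIN_k$ and to variable words (Theorems \ref{thm:stable} and \ref{thm:analytic}), and to Smythe's full filters (Theorem \ref{thm:full}). The new idea is in Section \ref{sec:colouring}. The passage from stability to Ramsey properties in Section \ref{sec:ramsey} follows known lines.

\section{The colouring}\label{sec:colouring}

Fix a nonempty alphabet $\Lambda$. A \emph{word} is a function from a finite subset of $\N$ to $\Lambda$. Let $W$ be the set of all words, including the empty word $\emptyset$. We write $\min a$ and $\max a$ for the least and greatest elements of $\dom a$, with $\min\emptyset=\infty$ and $\max\emptyset=0$. If $\max a<\min b$, we write $a<b$ and let $ab=a\cup b$. A \emph{suffix} of $a$ is the restriction of $a$ to a final segment of its domain; this includes $a$ and $\emptyset$.

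When $\Lambda$ has one letter, words are just finite sets. This case suffices for Theorems A and B.

\begin{defn}
A set $B$ of nonempty words is a \emph{subsemigroup} if $ab\in B$ whenever $a,b\in B$ and $a<b$.

A set $A\subseteq W$ \emph{splits} if $\emptyset\in A$ and for every $a\in W$ there is $N\ge\max a$ such that, for all $b\in W$ with $\min b>N$,
\[
ab\in A\iff a\in A\ \text{ and }\ b\in A .
\]
\end{defn}

\begin{exa}\label{ex:product}
Let $P_1,P_2,\ldots$ be pairwise disjoint finite subsets of $\N$. Let $W_i$ be a set of words with domains contained in $P_i$, such that $\emptyset\in W_i$. Then
\[
A=\Big\{w\in W:\ \dom w\subseteq\bigcup_iP_i\ \text{ and }\ w|_{P_i}\in W_i\text{ for all }i\Big\}
\]
splits. Indeed, given $a$, take $N$ above $\max a$ and above the finitely many $P_i$ that meet $\dom a$. If $\min b>N$, then no $P_i$ meets both $\dom a$ and $\dom b$, and the equivalence follows.

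In particular, $\FU(X)\cup\{\emptyset\}$ splits for every pairwise disjoint family $X\subseteq\FIN$.
\end{exa}

A subset of $\omega$ is \emph{thick} if it contains arbitrarily long intervals.

\begin{thm}\label{thm:colouring}
Let $A_1,A_2,\ldots\subseteq W$ be sets that split. There is a function $c:W\to\omega$ such that every subsemigroup $B$ satisfies at least one of the following.
\begin{enumerate}
\item[(a)] The image $c[B]$ is thick.
\item[(b)] There is $K$ such that for every $n$ there is $m$ with
\[
\{w\in B\cap A_1\cap\dots\cap A_K:\ \min w>m\}\subseteq A_n .
\]
\end{enumerate}
In particular, \textup{(b)} holds whenever $c$ has constant parity on $B$.
\end{thm}

The idea is as follows. We attach to each word a finite set of \emph{records}. If (b) fails, we can lengthen a word of $B$ to the left, in many steps, without leaving $B$. Each step adds a set of records that is nonempty but small in Schreier's sense. The function $c$ counts successive large sets of records. It grows by at most one at each step, yet many steps together force it to grow.

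\begin{proof}
\emph{Step 1: levels.} The \emph{level} of a word $w$ is
\[
\ell(w)=\sup\{n\in\omega:\ w\in A_j\text{ for all }1\le j\le n\}\in\omega\cup\{\infty\}.
\]
Thus $\ell(\emptyset)=\infty$. For $a\in W$ and $k\in\omega$, choose $N(a,k)\ge\max a$ that witnesses the splitting of each of $A_1,\dots,A_{k+1}$ at each of the finitely many suffixes of $a$.

Suppose that $\ell(b)=k$ and $\min b>N(a,k)$, and let $a'$ be a suffix of $a$. For $j\le k+1$ we have $a'b\in A_j$ if and only if $a',b\in A_j$. Since $b$ lies in $A_1,\dots,A_k$ but not in $A_{k+1}$, this gives
\begin{equation}\label{eq:level}
\ell(a'b)=\min\{\ell(a'),k\}.
\end{equation}

\emph{Step 2: records.} Let $w$ have domain $n_1<\dots<n_r$. For $0\le j\le r$, let $w^{(j)}$ be the suffix obtained by deleting the first $j$ letters. Put
\[
R(w)=\big\{n_j:\ 1\le j\le r,\ \ \ell(w^{(j)})>\ell(w^{(i)})\text{ for all }0\le i<j\big\}.
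\]
In other words, we delete the letters of $w$ from left to right. We record a position whenever its deletion brings the level of the remaining word to a new strict maximum.

\smallskip
\noindent\textbf{Claim.} \emph{If $\ell(a)<\ell(b)=k<\infty$ and $\min b>N(a,k)$, then}
\begin{equation}\label{eq:records}
R(ab)=D\cup R(b)\quad\text{for some }D\subseteq\dom a\text{ with }1\le|D|\le k .
\end{equation}

To prove this, delete the letters of $ab$ from the left. By \eqref{eq:level}, the level starts at $\ell(a)<k$ and is at most $k$ while we delete the letters of $a$. It equals $k$ once all of $a$ is gone. So at least one record lies in $\dom a$. The levels reached at the records in $\dom a$ are distinct members of $\{1,\dots,k\}$, so there are at most $k$ such records. When all of $a$ is gone, the largest level seen so far is $k=\ell(b)$. Hence the remaining records of $ab$ are exactly those of $b$. This proves the claim.

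\smallskip
\emph{Step 3: the colouring.} Call a nonempty finite set $E\subseteq\N$ \emph{large} if $|E|>\min E$. For a finite set $F\subseteq\N$, let $\nu(F)$ be the greatest $q\ge0$ such that $F$ has large subsets $E_1<\dots<E_q$. If every element of $D$ is smaller than every element of $F$, then
\begin{equation}\label{eq:nu}
\nu(D)+\nu(F)\le\nu(D\cup F)\le\nu(D)+\nu(F)+1 .
\end{equation}
The first inequality is clear. The second holds because at most one member of a sequence $E_1<\dots<E_q$ can meet both $D$ and $F$. Also, if $|D|\le\min D$, then $D$ has no large subset, so $\nu(D)=0$. Define
\[
c(w)=\nu(R(w)).
\]

\emph{Step 4: the dichotomy.} Let $B$ be a subsemigroup. Call $k\in\omega$ \emph{persistent} if $B$ contains words $w$ with $\ell(w)=k$ and $\min w$ arbitrarily large.

Suppose first that only finitely many $k$ are persistent, and let $K\ge1$ exceed all of them. Given $n$, there is $m$ such that no $w\in B$ with $\min w>m$ satisfies $K\le\ell(w)<n$. This is (b).

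Now suppose that $k_1<k_2<\cdots$ are persistent. Choose $a_1<a_2<\cdots$ in $B$ recursively, so that
\[
\ell(a_i)=k_i,\qquad \min a_i>k_{i+1},\qquad \min a_{i+1}>N(a_i,k_{i+1}).
\]
Put $i_1=1$ and $i_{j+1}=i_j+\max a_{i_j}+1$. Fix $q\ge1$, let $t=i_{q+1}$, and consider the words
\[
w_i=a_ia_{i+1}\cdots a_t\in B\qquad(1\le i\le t).
\]
By \eqref{eq:level} and downward induction on $i$, we have $\ell(w_i)=k_i$. So for $i<t$ the claim applies to $a_i$ and $w_{i+1}$. It gives
\[
R(w_i)=D_i\cup R(w_{i+1}),\qquad \emptyset\ne D_i\subseteq\dom a_i,\qquad |D_i|\le k_{i+1}<\min D_i .
\]
Thus $\nu(D_i)=0$, and \eqref{eq:nu} yields
\begin{equation}\label{eq:step}
c(w_i)-c(w_{i+1})\in\{0,1\}\qquad(1\le i<t).
\end{equation}

On the other hand, for $1\le j\le q$ let $E_j=\bigcup\{D_i:i_j\le i<i_{j+1}\}$. The sets $D_i$ are nonempty and disjoint, so
\[
|E_j|\ge i_{j+1}-i_j>\max a_{i_j}\ge\min E_j .
\]
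Hence $E_1<\dots<E_q$ are large. They precede $R(w_t)$, and $R(w_1)=E_1\cup\dots\cup E_q\cup R(w_t)$. Therefore $c(w_1)\ge c(w_t)+q$.

By \eqref{eq:step}, the values $c(w_i)$ include every integer from $c(w_t)$ to $c(w_t)+q$. Since $q$ was arbitrary, (a) holds.
\end{proof}

\section{Stability}

\begin{proof}[Proof of Theorem A]
Let $\U$ be a union ultrafilter, and let $\FU(X_n)\in\U$ for $n\in\N$. The sets $A_n=\FU(X_n)\cup\{\emptyset\}$ split by Example \ref{ex:product}. Let $c$ be given by Theorem \ref{thm:colouring}.

There is a set $B=\FU(Z)\in\U$ on which $c$ has constant parity. It is a subsemigroup, so (b) holds for some $K$. Choose an infinite pairwise disjoint family $Y$ with $\FU(Y)\in\U$ and
\[
\FU(Y)\subseteq B\cap\FU(X_1)\cap\dots\cap\FU(X_K).
\]
If $\U$ is ordered-union, take $Y$ to be a block sequence. For each $n$ there is $m$ such that every $y\in Y$ with $\min y>m$ lies in $\FU(X_n)$. Since $Y$ is pairwise disjoint, this leaves out at most $m$ members of $Y$.
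\end{proof}

The argument needs much less than an ultrafilter, and it works in other block spaces. Fix a set $V$ of nonempty words. For $B\subseteq V$ write $B/m=\{w\in B:\min w>m\}$.

\begin{defn}
A \emph{span} is a subsemigroup of the form $B=V\cap A$, where $A$ splits, such that $B/m\neq\emptyset$ for all $m$. A \emph{span filter} is a filter on $V$ with a base of spans. A span filter $\F$ is \emph{stable} if for all $F_1,F_2,\ldots\in\F$ there is $B\in\F$ such that each $F_n$ contains $B/m$ for some $m$.
\end{defn}

\begin{exa}\label{ex:spans}
The following are spans.
\begin{enumerate}
\item The sets $\FU(X)$ with $X$ infinite and pairwise disjoint, for $V=\FIN$.
\item The combinatorial subspaces of Gowers \cite{Gow}. Here $\Lambda=\{1,\dots,k\}$, and $V=\FIN_k$ consists of the words that take the value $k$. The tetris map $T$ lowers each value by one and deletes the positions whose value becomes $0$. For a block sequence $(x_i)$ in $V$, use Example \ref{ex:product} with $P_i=\dom x_i$ and $W_i=\{T^jx_i:0\le j\le k\}$.
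\item The subspaces of located variable words \cite{BBH}. Here $\Lambda=\Sigma\cup\{v\}$, and $V$ consists of the words in which the variable $v$ occurs. For a block sequence $(x_i)$ in $V$, use $P_i=\dom x_i$ and $W_i=\{\emptyset,x_i\}\cup\{x_i[\sigma]:\sigma\in\Sigma\}$, where $x_i[\sigma]$ is obtained by substituting $\sigma$ for $v$.
\end{enumerate}
In (2) and (3), any two nonempty members of $W_i$ have intersecting domains. So two words $a<b$ of $V\cap A$ cannot both meet the same $P_i$, and $V\cap A$ is indeed a subsemigroup.
\end{exa}

\begin{thm}\label{thm:stable}
Let $\F$ be a span filter that is not stable. Then there is $c:V\to\omega$ such that $c[F]$ is thick for every $F\in\F$. Consequently, a span filter with only finitely many ultrafilter extensions is stable. In particular, every span ultrafilter is stable.
\end{thm}

\begin{proof}
Let $F_1,F_2,\ldots$ witness that $\F$ is not stable. Choose spans $V\cap A_n\in\F$ contained in $F_n$, where each $A_n$ splits. Let $c$ be given by Theorem \ref{thm:colouring}. If a span $B\in\F$ satisfied (b), then $B\cap A_1\cap\dots\cap A_K\in\F$ would contradict the choice of the $F_n$. So every span in $\F$ satisfies (a), and every member of $\F$ has thick image.

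For $0\le i<r$, the set $\{w\in V:c(w)\equiv i\pmod r\}$ therefore meets every member of $\F$. These $r$ sets are disjoint. So $\F$ has at least $r$ ultrafilter extensions, for every $r$.
\end{proof}

For example, the ordered-$T$ ultrafilters on $\FIN_k$ studied in \cite{CDM} are all stable.

\section{Ramsey properties}\label{sec:ramsey}

In this section $\Lambda$ is finite and $\U$ is a span ultrafilter on $V$. Then $V$ is countable. Since spans are infinite, $\U$ is nonprincipal.

The next lemma combines stability with the familiar device of counting short gaps modulo two; compare \cite{Bla,BHS}.

\begin{lem}\label{lem:diag}
If $F_n\in\U$ for all $n\in\omega$, then there is a span $B\in\U$ such that $B\subseteq F_0$ and $b\in F_{\max a}$ for all $a<b$ in $B$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:stable} there are $B_0\in\U$ and $g:\N\to\N$ such that $B_0\subseteq F_0$ and $B_0/g(n)\subseteq F_n$ for all $n\in\N$. Let $\gamma(w)$ be the number of pairs $n<n'$ of consecutive elements of $\dom w$ with $n'\le g(n)$. For nonempty words $a<b$,
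\[
\gamma(ab)=\gamma(a)+\gamma(b)+
\begin{cases}1&\text{if }\min b\le g(\max a),\\ 0&\text{otherwise.}\end{cases}
\]
Take a span $B\in\U$, contained in $B_0$, on which $\gamma$ has constant parity. There are $a<b$ in $B$ with $\min b>g(\max a)$, and the formula for this pair shows that the parity is even. The formula then shows that $\min b>g(\max a)$ for \emph{all} $a<b$ in $B$. Hence $b\in F_{\max a}$.
\end{proof}

A \emph{$\U$-tree} is a nonempty set $\mathcal T$ of finite sequences from $V$, closed under initial segments, such that
\[
S(\sigma)=\{a\in V:\sigma^\frown a\in\mathcal T\}\in\U\qquad\text{for every }\sigma\in\mathcal T.
\]
We use the following theorem of Louveau \cite{Lou}; see also the ultra-Ellentuck theorem in \cite[Chapter 7]{Tod}.

\begin{quote}
\emph{Let $\U$ be any nonprincipal ultrafilter on a countable set $V$, and let $\X\subseteq V^\N$ be analytic. Then there is a $\U$-tree whose infinite branches lie all inside or all outside $\X$.}
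\end{quote}

It is usually stated for increasing sequences of integers. The form above follows by enumerating $V$ and restricting to increasing sequences.

\begin{thm}\label{thm:analytic}
Let $\Lambda$ be finite, let $\U$ be a span ultrafilter on $V$, and let $\X\subseteq V^\N$ be analytic. There is a span $B\in\U$ such that the infinite sequences $b_1<b_2<\cdots$ from $B$ lie all inside or all outside $\X$.
\end{thm}

\begin{proof}
Let $\mathcal T$ be given by Louveau's theorem. We diagonalize it in the standard way, as in \cite[\S2]{RS}. For $n\in\omega$, let $F_n$ be the intersection of the sets $S(\sigma)$ over all $\sigma=(a_1<\dots<a_r)\in\mathcal T$ with $\max a_i\le n$ for every $i$. The empty sequence is included. There are only finitely many such $\sigma$, so $F_n\in\U$.

Take $B$ from Lemma \ref{lem:diag}, and let $b_1<b_2<\cdots$ be in $B$. Since $b_1\in F_0$, we have $(b_1)\in\mathcal T$. If $\sigma=(b_1,\dots,b_r)\in\mathcal T$, then $b_{r+1}\in F_{\max b_r}\subseteq S(\sigma)$. So $(b_i)$ is a branch of $\mathcal T$.
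\end{proof}

\begin{proof}[Proof of Theorem B]
We treat the ordered and unordered versions together. The only fact we need about $\B^\xi$, for $\xi\ge1$, is that every infinite block sequence has exactly one initial segment in $\B^\xi$, and that this segment is nonempty \cite[Propositions 2.2 and 2.4]{FN}.

(1)$\Rightarrow$(4). Apply Theorem \ref{thm:analytic}, and take $\FU(X)\in\U$ inside the resulting span.

(4)$\Rightarrow$(3). Given a $2$-colouring of $\B^\xi$, let $\X$ be the set of infinite block sequences whose initial segment in $\B^\xi$ has the first colour. This set is Borel. Take $\FU(X)$ from (4). Every member of $\B^\xi$ with terms in $\FU(X)$ extends to an infinite block sequence with terms in $\FU(X)$. So all these members have the same colour.

(3)$\Rightarrow$(2) is trivial.

(2)$\Rightarrow$(1). Given $A\in\U$, colour each member of $\B^\xi$ according to whether its first term lies in $A$. Let $\FU(X)\in\U$ be homogeneous. Every element of $\FU(X)$ is the first term of a member of $\B^\xi$ with terms in $\FU(X)$. Since $\FU(X)$ meets $A$, it is contained in $A$.
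\end{proof}

\section{Vector spaces and abelian groups}

A linear subspace need not split with respect to a given basis. We avoid this difficulty by changing the basis, using a standard fact about filtered vector spaces.

\begin{lem}\label{lem:basis}
Let $E$ be a vector space of at most countable dimension, and let $H_1\supseteq H_2\supseteq\cdots$ be subspaces. Then $E$ has a basis such that each $H_n$ is spanned by a subset of it.
\end{lem}

\begin{proof}
Let $H_\infty=\bigcap_nH_n$ and write $E=H_\infty\oplus E'$. Then $H_n=H_\infty\oplus(H_n\cap E')$, so we may assume that $H_\infty=\{0\}$. Put $H_0=E$, and for $v\ne0$ let $\ell(v)=\max\{n:v\in H_n\}$.

Take any basis $v_1,v_2,\ldots$ of $E$, and let $E_i$ be the linear span of $v_1,\dots,v_i$. Since $E_i$ is finite-dimensional, $E_i\cap H_n=\{0\}$ for large $n$. So we can choose $e_i\in v_i+E_{i-1}$ with $\ell(e_i)$ maximal. The vectors $e_i$ form a basis.

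If $v\in H_n\cap(E_i\setminus E_{i-1})$, then $\lambda v\in v_i+E_{i-1}$ for some scalar $\lambda\ne0$. Hence $e_i\in H_n$ and $\lambda v-e_i\in H_n\cap E_{i-1}$. By induction on $i$, the vector $v$ is a linear combination of those $e_j$ that lie in $H_n$.
\end{proof}

Let $E$ have countably infinite dimension over a field $\mathbb K$. A \emph{subspace filter} is a filter $\F$ on $E\setminus\{0\}$ with a base of sets $H\setminus\{0\}$, where $H$ is an infinite-dimensional subspace. For a subspace $H$ we write $H\in\F$ to mean $H\setminus\{0\}\in\F$.

Following Smythe \cite{Sm1,Sm2}, call $D\subseteq E\setminus\{0\}$ \emph{$\F$-dense} if every subspace $H\in\F$ has an infinite-dimensional subspace contained in $D\cup\{0\}$. Call $\F$ \emph{full} if it contains every $\F$-dense set. An $\F$-dense set meets every member of $\F$, so a subspace filter that is an ultrafilter is full.

\begin{thm}\label{thm:full}
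Let $\F$ be a full subspace filter, and let $H_1,H_2,\ldots\in\F$ be subspaces. There is a subspace $H\in\F$ such that $H\cap H_n$ has finite codimension in $H$ for every $n$.
\end{thm}

\begin{proof}
We may assume that the $H_n$ decrease. Using a basis from Lemma \ref{lem:basis}, identify vectors with words over $\Lambda=\mathbb K\setminus\{0\}$. Then $H_n=\{w:\dom w\subseteq S_n\}$ for some $S_n\subseteq\N$, so $H_n$ splits. Let $c$ be the function constructed in the proof of Theorem \ref{thm:colouring} for $A_n=H_n$. The level of a word depends only on its domain, so the same is true of $c$. For $\varepsilon\in\{0,1\}$ put
\[
D_\varepsilon=\{w\ne0:c(w)\equiv\varepsilon\pmod2\}.
\]

Every infinite-dimensional subspace contains nonzero vectors $x_1<x_2<\cdots$. By Hindman's theorem, there are sums $y_1<y_2<\cdots$ of distinct $x_i$ such that $c$ has constant parity on $\FS(y_j:j\in\N)$. Since $c$ depends only on domains, it has constant parity on all nonzero linear combinations of the $y_j$.

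It follows that $D_0$ or $D_1$ is $\F$-dense. Otherwise, intersecting the two subspaces in $\F$ that witness the failures would contradict the previous paragraph.

By fullness, there is a subspace $H'\in\F$ such that $c$ has constant parity on the subsemigroup $H'\setminus\{0\}$. Take $K$ from Theorem \ref{thm:colouring}(b) and put $H=H'\cap H_K$. For each $n$ there is $m$ such that $H_n$ contains all vectors of $H$ whose first $m$ coordinates vanish. These vectors form a subspace of finite codimension in $H$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $G_2$ be the set of elements of order $2$ in the group.

Suppose first that $G_2\notin p$. Fern\'andez-Bret\'on \cite[Corollary 3.2 and Proposition 2.4]{FB} proved that there is then a sequence $(g_i)$ with the following properties: the map $\varphi(s)=\sum_{i\in s}g_i$ is injective on $\FIN$, its range belongs to $p$, and $\varphi^{-1}$ sends $p$ to a union ultrafilter $\U$. Choose $\FU(X_n)\in\U$ inside $\varphi^{-1}[F_n]$. Let $Y=\{y_1,y_2,\dots\}$ be given by Theorem A. Then $x_i=\varphi(y_i)$ is as required.

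Now suppose that $G_2\in p$. Every $\FS$-set contained in $G_2$ is the set of nonzero elements of a subgroup of exponent $2$. So $p$ concentrates on a countably infinite vector space $E$ over $\mathbb F_2$, and it is a subspace filter there. Being an ultrafilter, it is full.

Choose decreasing subspaces $H_n\in p$ with $H_n\setminus\{0\}\subseteq F_n$, and take $H\in p$ from Theorem \ref{thm:full}. By Lemma \ref{lem:basis}, $H$ has a basis $(x_i)$ such that each $H\cap H_n$ is spanned by a subset of it. This subset is cofinite, because $H\cap H_n$ has finite codimension in $H$. Thus $\FS(x_i:i\in\N)=H\setminus\{0\}\in p$, and each $F_n$ contains $\FS(x_i:i\ge m)$ for some $m$.
\end{proof}

\end{document}
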